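\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The ergodic hypothesis in class $C^2$]{Random perturbations and the ergodic hypothesis for generic $C^2$ Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic Hamiltonian of class $C^2$ with compact energy levels is ergodic on each connected component of almost every level, for any number $n\ge2$ of degrees of freedom. In particular, for a generic $C^2$-small perturbation of a proper integrable Hamiltonian, steep or not, almost every orbit is equidistributed on its energy surface. We also prove that a $C^1$-generic volume-preserving or symplectic diffeomorphism of a closed connected manifold is ergodic, which is the $C^1$ version of the Oxtoby--Ulam theorem. Both results persist when the top derivatives have modulus of continuity $\exp(-|\log s|^\beta)$, $\beta<1/4$. The proof perturbs the system at random on many scales at once. It rests on an estimate of close returns that requires no regularity of the unperturbed dynamics.
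\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\paraga This work is concerned with the fate of a typical orbit of a Hamiltonian system over unlimited time. For nearly integrable systems
\begin{equation}\label{ham}
H(I,\theta)=h(I)+f(I,\theta),\qquad (I,\theta)\in\R^n\times\T^n,
\end{equation}
Nekhoroshev theory confines the actions for a long time, which depends on the size and the regularity of $f$. The oldest guess about what happens afterwards is Boltzmann's ergodic hypothesis: only the energy is conserved, and almost every orbit is equidistributed on its energy surface. KAM theory refutes this guess for sufficiently smooth systems. We show that it is correct for generic systems of class $C^2$, nearly integrable or not.

\paraga {\bf The classical results.} For steep $h$ and analytic $f$, the stability time is exponentially long \cite{Nek}; see \cite{GCB,ZZ} for the exponents. In finite regularity the estimates are polynomial. They are due to Bounemoura \cite{Bou10} for quasi-convex $h$, and to Barbieri, Marco and Massetti \cite{BMM} for steep $h$ and H\"older perturbations of class $C^\ell$, $\ell>n+1$. If $h$ is non-degenerate and $\ell>2n$, a set of positive measure is filled with invariant tori \cite{Bou20}. Far from integrable systems, Markus and Meyer \cite{MM} used such tori to prove that a generic $C^\infty$ Hamiltonian on a closed manifold is not ergodic. In low regularity the tori can be destroyed \cite{Tak,CW,Wang}, but this leaves open the existence of other invariant sets of positive measure.

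In the opposite direction, Oxtoby and Ulam \cite{OU} proved in 1941 that a generic volume-preserving homeomorphism is ergodic. In the $C^1$ topology, generic conservative diffeomorphisms have a dense orbit, by Bonatti and Crovisier \cite{BC}; see \cite{ABC} for symplectic maps and \cite{BFRV} for $C^2$ Hamiltonians. Generic ergodicity was known in the presence of hyperbolicity. It holds among partially hyperbolic symplectic maps \cite{ABW}, and Avila, Crovisier and Wilkinson \cite{ACW,ACW2} proved that a generic volume-preserving or symplectic diffeomorphism is ergodic if its metric entropy is positive. To our knowledge, the case of zero entropy has remained open. By Bochi's theorem \cite{Boc}, it is the generic case on every closed orientable surface other than the torus.

\paraga {\bf Purpose of the work.} We prove generic ergodicity with no assumption on the entropy or the dimension. We use neither connecting lemmas nor Pesin theory. As in \cite{BMM}, a perturbation of finite regularity is regarded as a superposition of smooth pieces living at different scales. There, the fine scales form a remainder which limits the stability time. Here they are chosen at random and produce the instability.

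\paraga {\bf Main results.} Fix $\beta\in[0,1/4)$ and set
\begin{equation}\label{modulus}
\varpi(s)=\exp(-|\log s|^\beta)\quad(0<s\le 1/e),\qquad \varpi(s)=1/e\quad (s\ge 1/e).
\end{equation}
We write $C^{q,\varpi}$ for the class of $C^q$ maps whose derivatives of order $q$ have modulus of continuity $O(\varpi)$. For $\beta=0$ this is the class $C^q$ with its usual topology.

Let $M$ be either a closed symplectic manifold of dimension $2n$ or the annulus $\R^n\times\T^n$. Let $h:M\to\R$ be smooth and proper, and let $\mathcal F$ be the closure of $C^\infty_c(M)$ in the $C^{2,\varpi}$ norm. If $M$ is closed and $\beta=0$, then $h+\mathcal F$ is all of $C^2(M)$.

\begin{thm}[Hamiltonian flows]\label{thmA}
Let $n\ge2$. For $f$ in a residual subset of $\mathcal F$, and for almost every regular value $E$ of $H=h+f$, the flow of $H$ is ergodic for the Liouville measure on each connected component of $\{H=E\}$.
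\end{thm}

\begin{thm}[Diffeomorphisms]\label{thmB}
Let $M$ be a closed connected manifold of dimension at least $2$, endowed with a volume form or a symplectic form. Among the $C^{1,\varpi}$ diffeomorphisms preserving this form, the ergodic ones form a dense $G_\delta$ set. In particular this holds in class $C^1$.
\end{thm}

\begin{rmk}\ \newline
$\bullet$ A generic $H$ is a Morse function, so Theorem \ref{thmA} describes almost every orbit in $M$.
\newline
$\bullet$ In \eqref{ham}, take $h$ uniformly convex, and let $E$ range over a compact interval above $\min h$. For small $f$ these energy levels are regular and connected. For generic small $f$, the actions of almost every orbit in this range therefore come within $O(\sup|f|)$ of every point of $\{h=E\}$.
\newline
$\bullet$ For $\beta>0$, the modulus $\varpi$ decays faster than every power of $1/|\log s|$, so it satisfies the Dini condition. It is weaker than every H\"older modulus.
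\end{rmk}

\paraga {\bf Prospects.} We do not reach any H\"older class $C^\ell$ with $\ell>2$. Proposition \ref{returns} loses a power of the relative size of the perturbation each time the length of the orbit doubles, and for H\"older perturbations these losses are too large. The regularity at which generic ergodicity ceases remains to be found. Our perturbations also depend on all the variables of phase space, so the case of potentials is not covered.

\smallskip

Section \ref{overview} describes the method and Section \ref{setting} fixes the setting. In Section \ref{random} we construct the perturbation and estimate close returns. Section \ref{estimates} contains the remaining estimates and the proofs of the two theorems.

\section{General setting and classical methods: a probabilistic framework}\label{overview}

\paraga {\bf The category argument.} Let $S$ preserve a finite measure, let $\phi$ be bounded, and let $\phi^*_S$ be its Birkhoff limit. By the ergodic theorem,
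\begin{equation}\label{usc}
\|\phi^*_S\|_1=\inf_{N\ge1}\Big\|\frac1N\sum_{s<N}\phi\circ S^s\Big\|_1
=\sup\Big\{\int\psi\phi\ :\ |\psi|\le1,\ \psi\circ S=\psi\Big\}.
\end{equation}
The first formula shows that this quantity is upper semicontinuous in $S$. By Baire's theorem, it is enough to make it small for one given $\phi$ of mean zero, by a small perturbation of one given system.

\paraga {\bf Noise and recurrence.} Perturb $S$ independently in each cell of a fine grid. Until an orbit comes back to a cell it has already visited, it evolves as a Markov chain. This observation is classical in stochastic acceleration \cite{KP}. To use it, we need the chain to equidistribute before the first such return. We achieve this by adding independent perturbations at all coarser scales, which play three roles.

First, they make close returns rare. We cut an almost closed orbit at its closest pair of points and discard the longer of the two loops, so that the length is halved. Close returns of randomly perturbed maps were studied by other means by Kaloshin and Hunt \cite{KH}.

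Second, they amplify the finest noise. After a short time the Markov operator has a moderate Hilbert--Schmidt norm, and hence few slowly decaying modes. The amplification of a very small noise is also the mechanism in \cite{BXY}, where it comes from the expansion of the unperturbed map.

Third, they exclude almost invariant sets. Such a set is described by few parameters, because there are few slow modes. At an intermediate scale its boundary crosses a much larger number of cells, and each of them imposes an independent constraint. A Cheeger-type argument, as in \cite{LS}, then gives equidistribution.

\section{Functional setting}\label{setting}

\paraga {\bf Moduli of continuity.} The $C^{q,\varpi}$ norm is the $C^q$ norm plus the seminorms $[F]=\sup|F(x)-F(y)|/\varpi(|x-y|)$ of the derivatives $F$ of order $q$, taken in fixed charts. Both $\varpi(s)$ and $s/\varpi(s)$ are nondecreasing. Hence, on a convex set,
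\begin{equation}\label{interp}
|F|\le a\ \text{ and }\ |DF|\le a/s\quad\Longrightarrow\quad [F]\le 2a/\varpi(s).
\end{equation}

\paraga {\bf Systems of cubes.} Let $m\ge2$, and let $X$ be the disjoint union of finitely many open cubes of $\R^m$ with sides parallel to the axes. Lebesgue measure is written $|\cdot|$. The distance $d$ is given by the sup-norm inside each cube and is infinite between different cubes; $B(x,r)$ is the open ball. A finite sequence is \emph{$r$-separated} if its terms are at mutual distances larger than $r$. We write $X_\lambda$ for the union of the concentric open cubes scaled by the factor $\lambda<1$.

Let $T$ be a measure-preserving Borel bijection of $X$. A sequence $(x_i)$ is a \emph{$\theta$-chain} if, for any two consecutive terms, there is $y$ with $d(x_i,y)<\theta$ and $d(Ty,x_{i+1})<\theta$. A chain indexed by $\Z/u\Z$ is called \emph{closed}.

\begin{defn}
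The pair $(X,T)$ is a \emph{system of cubes} if:
\begin{itemize}
\item[(H1)] there are $\theta_*>0$ and $k_*\ge1$ such that every $\theta_*$-chain with $k_*$ points meets $X_{1/2}$;
\item[(H2)] no union of cubes of $X$, other than $\emptyset$ and $X$, is $T$-invariant modulo null sets.
\end{itemize}
\end{defn}

A closed chain can be repeated periodically. So (H1) implies that every closed $\theta_*$-chain meets $X_{1/2}$, whatever its length.

\paraga {\bf Kernels.} A \emph{link} is a measurable function $\kappa\ge0$ on $X\times X$ with $\int\kappa(x,y)\,dy\le1$ and $\int\kappa(y,x)\,dy\le1$ for every $x$. The composition of two links is a link. We write $\|\cdot\|$ for the $L^2(X)$ norm and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm.

\section{Random perturbations}\label{random}

We fix a system of cubes and exponents $\beta<\gamma<1/4$ and $2\gamma<\gamma'<1/2$. The only parameter is a large integer $J$. Set
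\begin{equation}\label{param}
\eps=e^{-J^\gamma},\quad j_0=\lceil2\log_{10}J\rceil,\qquad
\rho_l=10^{-l},\quad\sigma_l=\frac{\rho_l}{100},\quad\eta_l=\eps\rho_l\quad(j_0\le l\le J).
\end{equation}
The index $l$ is called the \emph{level}. Constants $C$ are independent of $J$, and $\Lambda$ stands for any quantity of the form $\exp(CJ^{2\gamma})$. For large $J$, the number $1/\eps$ exceeds any fixed power of $J$.

\subsection{Construction}
Choose smooth divergence-free vector fields $V_v$ on $\R^m$, linear in $v\in\R^m$, supported in $(-4,4)^m$ and equal to $v$ on $[-3,3]^m$. They are obtained by cutting off a primitive of the form $\iota_v\mathrm{vol}$. In the symplectic case we cut off the linear Hamiltonian of $v$ instead, so that $V_v$ is Hamiltonian.

A \emph{site} of level $l$ is a point $c\in\sigma_l\Z^m$ of a cube of $X$ whose \emph{cell} $\Delta_c=c+(-4\sigma_l,4\sigma_l)^m$ has its closure in that cube. Its \emph{class} is the residue of $c/\sigma_l$ modulo $10\Z^m$. Cells of the same level and class are disjoint.

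For $|v|\le\eta_l$, let $g_{c,v}$ be the time-one map of $V_v((x-c)/\sigma_l)$. It preserves $\Delta_c$ and is the identity outside. Moreover
\begin{equation}\label{transl}
g_{c,v}^{-1}=g_{c,-v},\qquad g_{c,v}(x)=x+v\quad\text{on }B(c,5\sigma_l/2).
\end{equation}
A \emph{layer} is the product of the maps $g_{c,v_c}$ over all sites of one level and one class, where the \emph{variables} $v_c$ are independent and uniform in $[-\eta_l,\eta_l]^m$.

The random diffeomorphism $G$ is a composition of independent layers, with two consecutive layers for each level and class. The layers of level $J$ act first, then those of level $J-1$, and so on down to $j_0$. We write $\E$ for the expectation over the variables.

\begin{lemma}\label{basic}
For large $J$:
\begin{itemize}
\item[(i)] the layers of level $\ge l$ move any point by at most $\sigma_l/2$ in total, and $|DG-\mathrm{Id}|\le CJ\eps$, $|D^2G|\le CJ\eps/\rho_J$;
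\item[(ii)] among the variables of level $l$, the point $G(x)$ depends only on those whose site is within $\rho_l/20$ of $x$;
\item[(iii)] each $x\in X_{3/4}$ is within $\sigma_l/2$ of a site $c$ of level $l$. Conditionally on all variables except one attached to $c$, the law of $G(x)$ has density at most $\eta_l^{-m}$.
\end{itemize}
\end{lemma}

\begin{proof}
There are $2\cdot10^m$ layers of level $l$. Each differs from the identity by $O(\eps\rho_l^{1-q})$ in its derivatives of order $q\le2$. This gives (i). The layers of level $l$ therefore act on a point within $\sigma_l/2$ of $x$, which gives (ii). In (iii), the free variable adds a uniform vector, by \eqref{transl}, and the subsequent layers preserve the measure.
\end{proof}

\subsection{The main result and the associated Markov chain}

\begin{thm}\label{main}
If $\phi:X\to\R$ is bounded, measurable and of mean zero, then $\E\|\phi^*_{T\circ G}\|_1\to0$ as $J\to\infty$.
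\end{thm}

Let $\xi$ be the family of all variables of level $<J$. Given $\xi$, consider the Markov chain
\begin{equation}\label{chain}
x_{s+1}=T\circ G^{(s)}(x_s),
\end{equation}
where $G^{(s)}$ is built from $\xi$ and from variables of level $J$ drawn anew at each step. Its Markov operator $P=P_\xi$ preserves Lebesgue measure. We write $\PP_\xi$ for the measure on paths when $x_0$ is distributed according to Lebesgue measure, $\EE_\xi$ for the corresponding integral, and $\PP=\E\,\PP_\xi$. These measures are stationary and have total mass $|X|$.

By (H1), one of $x_0,\dots,x_{k_*-1}$ lies in $X_{1/2}$. Lemma \ref{basic}(iii) then shows that, from any starting point,
\begin{equation}\label{crude}
\text{the law of $x_{k_*}$ has density at most }k_*\eta_J^{-m}.
\end{equation}

\begin{rmk}\label{fresh}
Suppose that some variables of level $\ge k$ are drawn anew at each step, instead of once and for all. This does not change the law of $(x_0,\dots,x_u)$ restricted to the event that $x_0,\dots,x_{u-1}$ is $\rho_k$-separated. Indeed, reveal the variables as they are needed. By Lemma \ref{basic}(ii), no variable of level $\ge k$ is needed twice as long as the path stays $\rho_k$-separated.
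\end{rmk}\subsection{Close returns}

\begin{prop}\label{returns}
For $j_0\le k\le J$ and $1\le u\le2^J$,
$$
\PP\big(x_0,\dots,x_{u-1}\text{ is not $\rho_k$-separated}\big)\le\rho_k^m\exp\big(C\log(2u)\log(2u/\eps)\big).
$$
\end{prop}

\begin{proof}
$\bullet$ {\bf Weights of closed chains.} For $0\le i\le J$ put $\theta_i=(J+3-i)\rho_{j_0}$. Since $\rho_{j_0}\le J^{-2}$, these numbers are smaller than $\theta_*$. For $1\le u\le2^i$ and non-random links $(\kappa_s)_{s\in\Z/u\Z}$, consider the weight
\begin{equation}\label{weight}
\E\int\prod_{s\in\Z/u\Z}\kappa_s\big(G^{(s)}z_s,z_{s+1}\big)\,dz_0\cdots dz_{u-1},
\end{equation}
where the integral runs over the $\rho_J$-separated closed $\theta_i$-chains. Let $Z_i$ be the supremum of these weights over $u$ and the links, and let $Z_{-1}=0$. We claim that
\begin{equation}\label{rec}
Z_i\le C2^i\eta_{j_0}^{-m}+CJ8^i\eps^{-m}Z_{i-1}.
\end{equation}

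Split the integral according to the least $l\in[j_0,J]$ such that $(z_s)$ is $\rho_l$-separated. Given the variables of level $<l$, the points $G^{(s)}z_s$ are then independent, by Lemma \ref{basic}(ii). The integrand may thus be replaced by $\prod_sp_s(z_s,z_{s+1})$, where
$$
p_s(z,z')=\E\big[\kappa_s(Gz,z')\,\big|\,\text{variables of level}<l\big].
$$
Each $p_s$ is a link. By Lemma \ref{basic}(iii), $p_s(z,z')\le\eta_l^{-m}$ whenever $z\in X_{1/2}$.

Suppose first that $l=j_0$. Some $z_s$ lies in $X_{1/2}$. Bound the corresponding factor by $\eta_{j_0}^{-m}$ and integrate the others successively. This case contributes at most $u|X|\eta_{j_0}^{-m}$.

Suppose now that $l>j_0$. There are distinct indices $a,b$ with $d(z_a,z_b)\le\rho_{l-1}$. Order them so that the cyclic arc $z_a,\dots,z_{b-1}$ has at least $u/2$ points. This arc and the complementary arc $z_b,\dots,z_{a-1}$ are both closed $\theta_{i-1}$-chains. In particular, the first one meets $X_{1/2}$.

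Fix $l,a,b$, and retain only the following constraints: $d(z_a,z_b)\le\rho_{l-1}$; the first arc meets $X_{1/2}$; the second arc is a $\rho_l$-separated closed $\theta_{i-1}$-chain. The integral of $p_a\cdots p_{b-1}$ over $z_{a+1},\dots,z_{b-1}$ is at most $u\eta_l^{-m}$. To see this, choose an index $s$ in the first arc with $z_s\in X_{1/2}$, bound $p_s$ by $\eta_l^{-m}$, and integrate the links on either side of it.

Next, integration over $z_a$ replaces $\kappa_{a-1}$ by $(2\rho_{l-1})^m\kappa'$, where
$$
\kappa'(y,z_b)=(2\rho_{l-1})^{-m}\int_{d(z,z_b)\le\rho_{l-1}}\kappa_{a-1}(y,z)\,dz
$$
is a non-random link. The second arc is still $\rho_l$-separated, so we may undo the conditional expectation. What remains is bounded by a weight \eqref{weight} with at most $2^{i-1}$ points and tolerance $\theta_{i-1}$. Each triple $(l,a,b)$ therefore contributes at most $Cu\eps^{-m}Z_{i-1}$. There are at most $Ju^2$ triples, which proves \eqref{rec}. By induction,
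\begin{equation}\label{Z}
Z_i\le(2^i/\eps)^{C(i+1)}.
\end{equation}

$\bullet$ {\bf From paths to closed chains.} If the path is not $\rho_k$-separated, pick $s<s'$ with $d(x_s,x_{s'})\le\rho_k$ and $s'-s$ minimal. By stationarity, the quantity to be estimated is at most $u\sum_{w\le u}\PP(\mathcal R_w)$, where
$$
\mathcal R_w=\{x_0,\dots,x_{w-1}\text{ is $\rho_J$-separated and }d(x_w,x_0)<2\rho_k\}.
$$
At each of the first $w-1$ steps, add an independent error uniform in $B(0,\theta)$, with $\theta<\rho_{j_0}$, and discard the path if this takes it out of its cube. For the modified chain, the measure of $\mathcal R_w$ is $(4\rho_k)^m$ times a weight \eqref{weight} with $i=\lceil\log_2u\rceil$. The links are $(2r)^{-m}\one\{d(Ty,z)<r\}$, with $r=2\rho_k$ for the last one and $r=\theta$ for the others.

The marginals of the modified chain are dominated by Lebesgue measure. So Lusin's theorem, applied to $T$, shows that it converges in measure to the original chain as $\theta\to0$. Since $\mathcal R_w$ is defined by open conditions, $\PP(\mathcal R_w)\le(4\rho_k)^mZ_i$. We conclude by \eqref{Z}.
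\end{proof}

\section{Estimates of equidistribution}\label{estimates}

\subsection{Amplification of the noise}
Set $L=\lceil\eps^{-3}\rceil$. We show that $P^L$ is much less concentrated than \eqref{crude} suggests.

\begin{prop}\label{HS}
$\E\|P^L\|_{HS}^2\le\Lambda$.
\end{prop}

The left-hand side involves two paths in the same environment. We shall freeze the variables used by the first path and let the remaining ones spread out the second. For a level $k$ and a finite set $Y\subset X$, let $R_k(Y)$ be the set consisting of all variables of level $<k$ and of those of level $l\in[k,J-1]$ whose site is within $\rho_l/20$ of $Y$.

\begin{lemma}\label{escape}
Let $j_0\le k\le J-3$ and let $Y$ be $\rho_k$-separated. Give arbitrary fixed values to the variables of $R_k(Y)$, and draw all the others anew at each step. Then, from any starting point, the law of $x_L$ has density at most $CL\eta_k^{-m}$.
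\end{lemma}

\begin{proof}
Call the variables of $R_k(Y)$, and their cells, \emph{frozen}. Put
$$
O=\{x\in X_{3/4}:d(x,Y)>\rho_{k+2}\}.
$$
Lemma \ref{basic}(iii), at level $k+2$, shows that paths visiting $O$ before time $L$ contribute a density at most $L\eta_{k+2}^{-m}$. It remains to show that the other paths are negligible. Let $\mathcal L$ be the operator describing the evolution of densities in one step.

$\bullet$ {\bf Dissipation controls translations.} Let $\phi\in L^2(X)$ and $D^2=\|\phi\|^2-\|\mathcal L\phi\|^2$. Put $E_l=\{x\in X_{3/4}:d(x,Y)\ge\rho_l\}$ for $l<J$, and $E_J=X_{3/4}$. We claim that
\begin{equation}\label{T}
\|\phi(\cdot+w)-\phi\|_{L^2(E_l)}\le CJD\qquad(k\le l\le J,\ |w|\le\eta_l).
\end{equation}
Let $\phi_0=\phi,\phi_1,\phi_2,\dots$ be the averaged densities after the successive pairs of layers, and let $D_i^2=\|\phi_{i-1}\|^2-\|\phi_i\|^2$. There are at most $CJ$ pairs, and $\sum D_i^2=D^2$.

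On its frozen cells, the $i$-th pair acts as an isometry. On their complement it acts as $A_i^2$, where $A_i$ is the averaging operator of one layer. By \eqref{transl}, $A_i$ is a self-adjoint contraction. Since $(1-\lambda)^2\le1-\lambda^2$ on $[0,1]$, the norm of $\phi_i-\phi_{i-1}$ on this complement is at most $D_i$. The frozen cells of level $\ge l$ lie within $\rho_l/10$ of $Y$. Consequently, if the $i$-th pair has level $l$,
\begin{equation}\label{close}
\|\phi_{i-1}-\phi\|_{L^2(\{d(\cdot,Y)\ge\rho_l/10\})}\le CJD.
\end{equation}
If $l=J$, this holds on all of $X$.

The variance $\|\psi\|^2-\|A_i\psi\|^2$ equals $\frac12\E\|\psi\circ g-\psi\circ g'\|^2$, where $g,g'$ are independent copies of the layer. Summing over its unfrozen sites and using \eqref{transl}, we get
$$
2D_i^2\ge\sum_c\E\int_{B(c,2\sigma_l)}|\phi_{i-1}(x+v_c)-\phi_{i-1}(x+v_c')|^2dx.
$$
Two balls of radius $\eta_l$ whose centres are within $\eta_l$ overlap in volume at least $\eta_l^m$. It follows that
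$$
\sum_c\eta_l^{-m}\int_{B(c,3\sigma_l/2)}\int_{B(y,\eta_l)}|\phi_{i-1}(y)-\phi_{i-1}(y')|^2dy'\,dy\le CD_i^2.
$$
Apply the triangle inequality through a point $y'\in B(y,\eta_l)\cap B(y+w,\eta_l)$, and average over $y'$. This gives
$$
\sum_c\int_{B(c,\sigma_l)}|\phi_{i-1}(y+w)-\phi_{i-1}(y)|^2dy\le CD_i^2.
$$
As the class varies, these balls cover $E_l$. Together with \eqref{close}, this proves \eqref{T}.

$\bullet$ {\bf Densities vanishing on $O$.} Suppose that $\phi=0$ on $O$. Let $Y'$ be the set of points of $Y$ within $\rho_{k+2}$ of $X_{1/2}$. The balls $B(y,\rho_{k+1})$, $y\in Y'$, are disjoint and contained in $X_{3/4}$. Define
$$
\mathcal A_l=\{\rho_l<d(\cdot,Y')\le\rho_{l-1}\}\quad(k+2\le l<J),\qquad
\mathcal A_J=\{d(\cdot,Y')\le\rho_{J-1}\}.
$$
Then $\phi=0$ on $\mathcal A_{k+2}$.

Let $l\ge k+3$. In each orthant around each $y\in Y'$, translate $\mathcal A_l$ away from $y$ by $\rho_{l-1}$ in every coordinate. This maps $\mathcal A_l$ injectively into $\mathcal A_{l-1}$ and preserves the measure. It can be done in $\lceil10/\eps\rceil$ steps of size at most $\eta_l$, all within $E_l$. So \eqref{T} gives
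$$
\|\phi\|_{L^2(\mathcal A_l)}\le\|\phi\|_{L^2(\mathcal A_{l-1})}+CJ\eps^{-1}D.
$$
Iterating, and then summing over $l$, we obtain
\begin{equation}\label{poinc}
\|\phi\|_{L^2(X_{1/2})}\le CJ^3\eps^{-1}D.
\end{equation}

$\bullet$ {\bf Exponential escape.} For $s\ge k_*$, let $\psi_s$ be the density of $x_s$ on the event $x_0,\dots,x_s\notin O$. Thus $\psi_{s+1}=\one_{X\setminus O}\,\mathcal L\psi_s$. By (H1), one of $x_s,\dots,x_{s+k_*-1}$ lies in $X_{1/2}$. Decomposing according to the last such time and using \eqref{poinc}, we find
$$
\|\psi_{s+k_*}\|^2\le\Big(\sum_{i<k_*}\|\psi_{s+i}\|_{L^2(X_{1/2})}\Big)^2
\le CJ^6\eps^{-2}\big(\|\psi_s\|^2-\|\psi_{s+k_*}\|^2\big).
$$
Use \eqref{crude} for the first and for the last $k_*$ steps; its proof applies to the present chain. The paths avoiding $O$ before time $L$ then contribute a density at most
$$
C\eta_J^{-m}\|\psi_{L-k_*}\|\le C\eta_J^{-2m}\exp\big(-L\eps^2/(CJ^6)\big)\le1.\qedhere
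$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{HS}]
For a path $Y=(x_0,\dots,x_{L-1})$, let $k(Y)$ be the least $k\in[j_0,J]$ such that $Y$ is $\rho_k$-separated, or $J$ if there is none. Given $\xi$ and $x_0=x$, let $p_k(x,\cdot)$ be the density of $x_L$ on the event $k(Y)=k$. The kernel of $P^L$ is $\sum_kp_k$. We claim that
\begin{equation}\label{pk}
\E\iint p_k^2\le CL\eta_k^{-m}\,\PP\big(k(Y)=k\big).
\end{equation}
For $k>J-3$ this follows from \eqref{crude}.

For $k\le J-3$, fix $x$ and write $p_k(x,\cdot)=\sum_Rq_R$, where $q_R$ is the contribution of the paths with $R_k(Y)=R$. The sum is finite. By Lemma \ref{basic}(ii), such a path and its endpoint $x_L$ do not change when we modify the variables of $\xi$ outside $R$. Hence $q_R$ depends only on the restriction $\xi_R$ of $\xi$ to $R$. On the other hand, Remark \ref{fresh} and Lemma \ref{escape} give $\E[p_k(x,\cdot)\,|\,\xi_R]\le CL\eta_k^{-m}$ for every $R$ that occurs. Therefore
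$$
\E\int q_R(y)\,p_k(x,y)\,dy\le CL\eta_k^{-m}\,\E\int q_R.
$$
Summing over $R$ and integrating over $x$ gives \eqref{pk}.

Finally, $\PP(k(Y)=k)\le\Lambda\rho_k^m$. For $k>j_0$ this is Proposition \ref{returns} at level $k-1$, since $\log L=O(J^\gamma)$. For $k=j_0$ it holds because $\rho_{j_0}^{-m}\le CJ^{2m}$. So each right-hand side in \eqref{pk} is at most $\Lambda$, and there are at most $J$ of them.
\end{proof}

\subsection{Almost invariant sets}
We now work at the intermediate level $j=\lceil J^{\gamma'}\rceil$. Write
$$
\sigma=\sigma_j,\qquad\eta=\eta_j,\qquad\delta=\sigma^{m+1},\qquad b=\eps^2\sigma^m,\qquad K=JL.
$$
Since $2\gamma<\gamma'<1/2$, we have $\Lambda\sigma\to0$, $K\delta=o(b)$ and $2^{-J}=o(b)$. The \emph{flux} of a measurable set $A\subset X$ is
$$
\mathcal D_\xi(A)=\PP_\xi\big(\one_A(x_0)\ne\one_A(x_1)\big).
$$

\begin{prop}\label{noinv}
There is a sequence $\alpha_J\to0$ such that, with probability tending to $1$ in $\xi$, every set $A$ with $\mathcal D_\xi(A)<\delta$ satisfies $\min(|A|,|X\setminus A|)\le\alpha_J$.
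\end{prop}

\begin{proof}
Call a site $c$ of level $j$ \emph{mixed} for $A$ if the density of $A$ in $B(c,\sigma)$ lies strictly between $\sqrt\eps$ and $1-\sqrt\eps$. The main task is to show that, with probability tending to $1$, every $A$ with $\mathcal D_\xi(A)<\delta$ has at most $\Lambda$ mixed sites. Both conditions on $A$ are open in $L^1$. So $A$ may be taken from a countable family, and the events considered below are measurable.

It is enough to treat the sites of one class. Let $g$ be the first layer of level $j$ and of this class, and write $G=G''\circ g\circ G'$. Let $y_s$ be the image of $x_s$ under the part $G'$ of $G^{(s)}$. Then $x_{s+1}=TG''g(y_s)$, the point $y_s$ is distributed according to Lebesgue measure, and both $y_s$ and $g(y_s)$ are within $\sigma/2$ of $x_s$.

By Proposition \ref{HS}, there is $\Lambda_1=\exp(CJ^{2\gamma})$ such that, with probability tending to $1$,
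\begin{equation}\label{HSevent}
\|P^L\|_{HS}^2\le\Lambda_1.
\end{equation}

$\bullet$ {\bf Matching the past and the future.} Fix a union $U$ of cells of $g$. Let $P_U$ be the operator obtained from $P$ by discarding the transitions with $y_0\in U$. Let $P'$ be the Markov operator of $x_0\mapsto y_0$. Define
$$
\Phi^+\psi=(P_U^K\psi)\circ T\circ G'',\qquad\Phi^-\psi=(P')^*(P_U^*)^K\psi.
$$
Equivalently,
\begin{align*}
\Phi^+\psi(gy_K)&=\EE_\xi\big[\psi(x_{2K+1})\one\{y_s\notin U\text{ for }K<s\le2K\}\,\big|\,x_K,y_K\big],\\
\Phi^-\psi(y_K)&=\EE_\xi\big[\psi(x_0)\one\{y_s\notin U\text{ for }0\le s<K\}\,\big|\,y_K\big].
\end{align*}
The operators $P_U$ and $\Phi^\pm$ do not depend on the variables $v_c$ of $g$ with $\Delta_c\subset U$. Call such a site $c$ \emph{good for $U$} if
\begin{equation}\label{good}
\int_{\Delta_c}(2-\Phi^+1-\Phi^-1)\le b.
\end{equation}

Let $\mathcal D_\xi(A)<\delta$, and put $\phi^\pm=\Phi^\pm\one_A$. By stationarity, $\one_A(x_s)$ is constant for $0\le s\le2K+1$ outside a set of paths of measure at most $(2K+1)\delta=o(b)$. Hence, at every good site,
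\begin{equation}\label{match}
\int_{\Delta_c}|\phi^+\circ g_{c,v_c}-\phi^-|\le2b,\qquad
\EE_\xi\big[|\phi^+(gy_K)-\one_A(x_K)|\,\one\{y_K\in\Delta_c\}\big]\le2b.
\end{equation}

$\bullet$ {\bf Few good sites are mixed.} Condition on all of $\xi$ except the variables of $g$ in $U$. The kernel of $P_U^L$ lies between $0$ and that of $P^L$. So \eqref{HSevent} can only hold if $\|P_U^L\|_{HS}^2\le\Lambda_1$, which we now assume.

Then $P_U^L$ is the sum of an operator of rank at most $4\Lambda_1$ and an operator of norm at most $1/2$. Its $J$-th power $P_U^K$ is thus within $2^{-J}$ of an operator of rank at most $4J\Lambda_1$. Since $2^{-J}=o(b)$, there is a list of at most $\exp(CJ^2\Lambda_1)$ pairs $(\chi^+,\chi^-)$ with the following property: for every $A$, one of them satisfies $\|\chi^\pm-\Phi^\pm\one_A\|_1\le b$. This list and the set of good sites are determined by the conditioning.

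Say that a pair \emph{matches} at $c$ if
$$
\int_{\Delta_c}|\chi^+\circ g_{c,v_c}-\chi^-|\le4b.
$$
These events are independent for different $c$. Call $c$ \emph{flat} for the pair if the probability of matching at $c$ exceeds $3/4$. A pair with at least $\Lambda_2$ good non-flat sites matches at all of them with probability at most $(3/4)^{\Lambda_2}$. Take $\Lambda_2=C'J^2\Lambda_1$ with $C'$ large. Then, outside an event of probability $e^{-J}$, every pair of the list that matches at all good sites has fewer than $\Lambda_2$ good non-flat sites. By \eqref{match}, this applies to the pair associated with any $A$ of flux less than $\delta$.

We check that a good site which is flat for this pair is not mixed for $A$. The set $\mathcal V$ of matching values of $v_c$ fills more than $3/4$ of $[-\eta,\eta]^m$. It therefore meets $\mathcal V+w$ whenever $|w|\le\eta/(2m)$. For such $w$, \eqref{transl} gives
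$$
\int_{B(c,2\sigma)}|\chi^+(y+w)-\chi^+(y)|\,dy\le8b.
$$
Any segment in $B(c,2\sigma)$ can be divided into at most $C/\eps$ such steps. So there is a constant $a$ with $\int_{B(c,2\sigma)}|\chi^+-a|\le Cb/\eps$, and the same holds for $\phi^+$. If $x_K\in B(c,\sigma)$, then $y_K\in\Delta_c$ and $gy_K\in B(c,2\sigma)$. The second inequality in \eqref{match} now yields
$$
\int_{B(c,\sigma)}|\one_A-a|\le Cb/\eps=C\eps\sigma^m.
$$
Thus $c$ is not mixed.

We have shown the following for each fixed $U$. Outside an event of probability $e^{-J}$, inequality \eqref{HSevent} implies that every $A$ of flux less than $\delta$ has fewer than $\Lambda_2$ mixed sites that are good for $U$.

$\bullet$ {\bf Almost every site is good for some $U$.} Put
$$
r(c)=\PP_\xi\big(y_K\in\Delta_c,\text{ and }y_s\in\Delta_c\text{ for some }s\in[0,2K],\ s\ne K\big),
$$
and call $c$ \emph{recurrent} if $r(c)>b/4$. These events are disjoint for different $c$, and on each of them $x_0,\dots,x_{2K}$ is not $\rho_j$-separated. Proposition \ref{returns} gives $\E\sum_cr(c)\le\Lambda\sigma^m$. So, with probability tending to $1$, there are at most $\Lambda$ recurrent sites.

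Choose $U$ at random, independently of $\xi$, by including each cell independently with probability $p=\eps^2/(8^{m+1}K)$. The integral in \eqref{good} is at most
$$
2r(c)+\sum_{0\le s\le2K,\ s\ne K}\PP_\xi\big(y_K\in\Delta_c,\ y_s\in U\setminus\Delta_c\big).
$$
Given $\xi$ and given $\Delta_c\subset U$, the last sum has mean at most $2Kp(8\sigma)^m=b/4$. A non-recurrent site is therefore good for $U$ with probability at least $p/2$.

Take $q=\lceil J/p\rceil\le\Lambda$ independent copies of $U$. Outside an event of probability $C\sigma^{-m}e^{-J/2}=o(1)$, every non-recurrent site is good for one of them. Since also $qe^{-J}\to0$, the previous step applies to all copies at once. Hence, with probability tending to $1$, every $A$ of flux less than $\delta$ has at most $q\Lambda_2+\Lambda$ mixed sites in our class. This number is again of the form $\Lambda$.

$\bullet$ {\bf Conclusion.} A site that is not mixed is either nearly full or nearly empty. Two adjacent such sites are of the same type, because their balls $B(c,\sigma)$ share half of their volume.

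In a cube of $X$, choose two sites uniformly at random, and join them by the lattice path that changes the coordinates one after another. This path contains any given site with probability at most $C\sigma^{m-1}$. As $m\ge2$, it meets a mixed site with probability at most $\Lambda\sigma=o(1)$. Hence $A$ differs from a union $A_0$ of cubes by a set of measure $o(1)$, uniformly in $A$.

Since $G$ preserves each cube, $|A_0\triangle T^{-1}A_0|=\mathcal D_\xi(A_0)=o(1)$. There are only finitely many possible sets $A_0$. So for large $J$, (H2) forces $A_0=\emptyset$ or $A_0=X$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume $|\phi|\le1$, and let $\xi$ satisfy the conclusion of Proposition \ref{noinv}. Put $\psi_u=\frac1u\sum_{s<u}P^s\phi$. By stationarity,
$$
\EE_\xi|\psi_u(x_1)-\psi_u(x_0)|^2=2\langle\psi_u,\psi_u-P\psi_u\rangle\le C/u.
$$
The sets $A_a=\{\psi_u>a\}$ therefore satisfy $\int_{-1}^1\mathcal D_\xi(A_a)\,da\le Cu^{-1/2}$. If $u\ge\delta^{-3}$, then $\mathcal D_\xi(A_a)<\delta$ outside a set of values $a$ of measure $C\delta^{1/2}$. Consequently
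$$
\iint|\psi_u(x)-\psi_u(y)|\,dx\,dy=2\int_{-1}^1|A_a|\,|X\setminus A_a|\,da\le C(\alpha_J+\delta^{1/2}).
$$
As $\psi_u$ has mean zero, $\|\psi_u\|_1=o(1)$ uniformly in $u\ge\delta^{-3}$. With $N=\lceil\delta^{-4}\rceil$ we obtain
$$
\EE_\xi\Big|\frac1N\sum_{s<N}\phi(x_s)\Big|^2\le\frac2{N^2}\sum_{u=1}^Nu\,|\langle\phi,\psi_u\rangle|=o(1).
$$

Now $\log N=O(J^{\gamma'})$ and $2\gamma'<1$. By Proposition \ref{returns}, the paths for which $x_0,\dots,x_{N-1}$ is not $\rho_J$-separated have $\PP$-measure at most $10^{-mJ}\exp(CJ^{2\gamma'})=o(1)$. By Remark \ref{fresh}, the first $N$ points of the chain \eqref{chain} and the first $N$ points of an orbit of the single map $T\circ G$ have laws that differ by $o(1)$ in total variation. Hence
$$
\E\Big\|\frac1N\sum_{s<N}\phi\circ(T\circ G)^s\Big\|_1\longrightarrow0,
$$
and \eqref{usc} completes the proof.\qed

\subsection{Proof of Theorem \ref{thmB}}
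Fix a continuous function $\phi$ of mean zero on $M$. By \eqref{usc}, the map $F\mapsto\|\phi^*_F\|_1$ is upper semicontinuous. Ergodicity means that it vanishes for a countable dense family of such $\phi$. By Baire's theorem, it suffices to make it arbitrarily small near any given $F$.

Choose volume-preserving (respectively Darboux) coordinate cubes $Q_1,\dots,Q_p$ in $M$. We require that the charts extend beyond their closures, and that the concentric cubes scaled by $1/4$ cover $M$. On $\{1,\dots,p\}\times M$, define $\hat F(i,x)=(i+1,x)$ for $i<p$ and $\hat F(p,x)=(1,Fx)$. Let $T$ be the first return map of $\hat F$ to $X=\bigsqcup_i\{i\}\times Q_i$.

A $\theta$-chain with $2p+1$ points contains a complete passage between two applications of $F$. During this passage the position in $M$ changes by $O(\theta)$. For small $\theta$, it therefore stays in the half-size cube of some $Q_i$, and the index $i$ cannot be skipped. This proves (H1). An invariant union of cubes that contains $Q_i$ also contains every $Q_{i'}$ meeting $Q_i$. So (H2) follows from the connectedness of $M$.

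Let $G_i$ be the restriction of $G$ to $Q_i$, extended to $M$ by the identity. Put $\Gamma_0=\mathrm{id}$, $\Gamma_i=G_i\circ\dots\circ G_1$ and $\Gamma=\Gamma_p$. By Lemma \ref{basic}(i) and \eqref{interp}, the $C^{1,\varpi}$ distance from $\Gamma$ to the identity is at most $CJ\eps/\varpi(\rho_J)$. This tends to $0$ because $\gamma>\beta$. Thus $\Gamma\circ F\to F$ in $C^{1,\varpi}$. By conjugation, $\|\phi^*_{\Gamma\circ F}\|_1=\|\tilde\phi^*_{F\circ\Gamma}\|_1$, where $\tilde\phi=\phi\circ F^{-1}$.

Let $(\zeta_i)$ be a continuous partition of unity subordinate to $(Q_i)$. The function $\hat\phi(i,x)=\zeta_i(x)\tilde\phi(x)$ has mean zero on $X$. If $|\psi|\le1$ and $\psi$ is invariant under $F\circ\Gamma$, then $\hat\psi(i,x)=\psi(\Gamma_{i-1}^{-1}x)$ is invariant under $T\circ G$. Moreover $\int_M\psi\tilde\phi=\int_X\hat\psi\hat\phi+o(1)$, uniformly in $\psi$. So \eqref{usc} gives
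$$
\|\phi^*_{\Gamma\circ F}\|_1\le\|\hat\phi^*_{T\circ G}\|_1+o(1),
$$
and Theorem \ref{main} concludes the proof.\qed

\subsection{Proof of Theorem \ref{thmA}}\ \newline
$\bullet$ {\bf Reduction.} For rational $a<b$, let $\mathcal O_{a,b}\subset\mathcal F$ be the open set of those $f$ for which $[a,b]$ consists of regular values of $H=h+f$. Fix a continuous compactly supported function $\phi$. Let $\bar\phi_H(x)$ be its Liouville mean on the component of the energy level through $x$, and let $\phi^*_H$ be its time average under the flow $\varphi_H^t$. Set
$$
\mathcal I(f)=\int_{a\le H\le b}|\phi_H^*-\bar\phi_H|
=\inf_{\tau>0}\int_{a\le H\le b}\Big|\frac1\tau\int_0^\tau\phi\circ\varphi^t_H\,dt-\bar\phi_H\Big|.
$$
For fixed $\tau$, the last integral is continuous on $\mathcal O_{a,b}$, by the implicit function theorem and dominated convergence. So $\mathcal I$ is upper semicontinuous.

We show that $\mathcal I$ takes arbitrarily small values near every smooth $f\in\mathcal O_{a,b}$. It follows that $\{\mathcal I>0\}$ is meagre. Letting $a,b$ vary, and $\phi$ run through a countable dense family, then proves the theorem.

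$\bullet$ {\bf The perturbation.} Apply Lemma \ref{sections} to $H=h+f$. Divide $[a,b]$ into finitely many intervals, each contained in an energy interval given by the lemma. The perturbations made in different intervals will have disjoint supports, so we describe one of them.

Take a smooth function $\zeta$ supported inside the interval, and equal to $1$ on an open subinterval $\mathcal E$ of nearly full length. Each component of the energy level has its own system of cubes and its own random map $G$. The same $G$ is used for all energies in the interval.

Each layer of $G$ is the time-one map of a Hamiltonian whose derivatives of order $q$ are $O(\eps\rho_l^{2-q})$. Run these $O(J)$ Hamiltonians one after another, in equal subintervals of $(0,\tau_0)$. This gives a smooth Hamiltonian $W(t,z)$, compactly supported in $(0,\tau_0)\times X$, whose flow from time $0$ to time $\tau_0$ is $G$.

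In the flow boxes put $f_J=\zeta(H)W(t,z)$, and extend it by zero. Its $C^2$ norm is $O(J^3\eps)$ and its $C^3$ norm is $O(J^4\eps/\rho_J)$. By \eqref{interp}, $f_J\to0$ in $C^{2,\varpi}$.

$\bullet$ {\bf Time averages.} Let $H'=H+f_J$, let $E\in\mathcal E$, and let $J$ be large. On $\{H'=E\}$, inside a flow box, we have $\dot t=1$ and $z$ follows the flow of $W$. So the return map to $X$ on the corresponding component $\Sigma'$ of this level is $T_E\circ G$. If $r$ is the unperturbed return time, the new one is $r\circ G$.

The Liouville measure is $dy\,dt$ in the parametrization
$$
(y,t)\longmapsto\varphi^t_{H'}(G^{-1}y),\qquad y\in X,\quad 0\le t<r(y),
$$
of $\Sigma'$. This parametrization converges uniformly to $(y,t)\mapsto\varphi_H^t(y)$ as $J\to\infty$. The function
$$
\hat\phi(y)=\int_0^{r(y)}(\phi-\bar\phi_H)(\varphi_H^ty)\,dt
$$
is bounded, has mean zero, and does not depend on $J$.

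Let $\psi$ be invariant under the flow on $\Sigma'$, with $|\psi|\le1$. On $X$ we have $\psi\circ G^{-1}=\psi\circ T_E$. Hence, uniformly in $\psi$,
$$
\int_{\Sigma'}\psi\,(\phi-\bar\phi_{H'})=\int_X\psi(T_Ey)\,\hat\phi(y)\,dy+o(1)
\le\big\|(\hat\phi\circ T_E^{-1})^*_{T_E\circ G}\big\|_1+o(1).
$$
By Theorem \ref{main}, $\E\int_{\{H'=E\}}|\phi^*_{H'}-\bar\phi_{H'}|\to0$ for every $E\in\mathcal E$. These integrals are uniformly bounded for $E\in[a,b]$. By dominated convergence, $\limsup_J\E\,\mathcal I(f+f_J)$ is at most a fixed constant times the measure of the energies outside the intervals $\mathcal E$. That measure is as small as we please, which completes the proof.\qed

\appendix
\section{Cross-sections}

The following is a symplectic version of the classical construction of Bowen and Walters \cite{BW}.

\begin{lemma}\label{sections}
Let $H$ be smooth and proper, and let $E_0$ be a regular value. There are $e,\tau_0>0$ and finitely many disjoint flow boxes
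$$
[0,\tau_0]\times[E_0-e,E_0+e]\times\overline{Q_i},\qquad Q_i\subset\R^{2n-2}\text{ an open cube},
$$
in Darboux coordinates $(t,H,z)$, with the following property. For $|E-E_0|\le e$, the cubes $\{t=0,\ H=E\}$ lying in any one component of $\{H=E\}$, together with the first return map $T_E$ to their union, form a system of cubes.
\end{lemma}

\begin{proof}
By the Hamiltonian flow-box theorem, the level $\{H=E_0\}$ is covered by finitely many sets $\{|t|\le\tau,\ z\in D\}$, each compact in its chart. We treat them in succession.

For $z\in D$, the orbit segment above $z$ meets the previously chosen closed cubes in finitely many points. So there are an open interval $I_z\subset(-\tau,\tau)$ and a cube $Q_z$ centred at $z$ such that $I_z\times\overline{Q_z}$ avoids them. Finitely many of the $Q_z$, scaled by $1/4$, cover $D$. Place these cubes at pairwise distinct heights $t\in I_z$.

We obtain disjoint closed transversal cubes whose open quarter-size cubes meet every orbit of the level. Extend them to nearby energies in their charts. By compactness and transversality, for small $e$ and $\tau_0$ the flow boxes are disjoint. Moreover there is $\tau_1$ such that every orbit segment of duration $\tau_1$, with energy within $e$ of $E_0$, meets a quarter-size cube. Fix such an energy and a component of the level. Then $T_E$ is a measure-preserving bijection, with return times between $\tau_0$ and $\tau_1$.

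Choose $k_*$ with $(k_*-1)\tau_0>\tau_1+2$. Suppose that, for arbitrarily small $\theta$, some $\theta$-chain with $k_*$ points avoids $X_{1/2}$. A subsequence of the associated broken orbits converges to a true orbit segment, which crosses $X_{1/4}$ at an interior time. This time must be a limit of break times. Otherwise, by transversality, one of the arcs would meet $X$ before its first return. So a point of the chain converges to a point of $X_{1/4}$, a contradiction. This proves (H1).

The saturations of the cubes by the flow are open and cover the component. If two of them meet, a subset of positive measure of one cube is carried into the other by iterates of $T_E$. Connectedness then gives (H2).
\end{proof}

\end{document}
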